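\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\I}{^{-1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[Finite quotients of anisotropic groups]{Finite quotients of anisotropic groups that split over a quadratic extension}
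\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, over an arbitrary field $k$, a congruence subgroup theorem for the anisotropic simply connected groups $G$, of any type, that split over a quadratic extension $L$. It concerns the normal subgroup $G(k)^L$ swept out by rational curves with poles in $L$. Every normal subgroup of finite index in $G(k)^L$ is closed for the valuations of $k$, up to a solvable group of derived length at most $3$. We deduce that the conjectured solvability of the finite quotients of $G(k)$ holds for all groups of type $G_2$ over all infinite fields. We also obtain solvability for $G(k)^L$ in every type, including $E_8$, when for instance $k$ contains $\mathbb{R}$ and $L=k(\sqrt{-1})$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the following conjecture.

\begin{conjecture}\label{conj}
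Let $G$ be a reductive group over an infinite field $k$. Then every finite quotient of $G(k)$ is solvable.
\end{conjecture}

See \cite{RSS02}; in \cite{CM11} and \cite{AZ11} it is credited to Prasad and Rapinchuk. The last two papers ask whether an anisotropic group can have a non-trivial split spherical $BN$-pair, and Prasad \cite{Pra14} has shown that it cannot. Both papers point to Conjecture~\ref{conj} as the related, deeper problem. It governs the $BN$-pairs with finite building when no splitting is assumed.

The conjecture is known for the multiplicative group of a finite dimensional division algebra \cite{Seg99,RS01,RSS02}. The proof shows that a minimal counterexample is continuous for a valuation, and it uses the classification of finite simple groups. Over global fields Conjecture~\ref{conj} follows from the Margulis--Platonov conjecture, whose proof is completed in the preprints \cite{OAI26a,OAI26b}. For groups over number fields that split over a quadratic extension, this goes back to Margulis \cite{Mar80}, Borovoi \cite{Bor85} and Chernousov \cite{Che90}. We know of no earlier result for anisotropic groups of exceptional type over arbitrary fields.

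Throughout, $L/k$ is a separable quadratic extension with conjugation $x\mapsto\bar x$, and $G$ is a simply connected semisimple $k$-group that is \emph{anisotropic over $k$ and split over $L$}. Such groups exist in every type; all compact real forms and all anisotropic groups of type $G_2$ are examples. If $G\neq1$ then $k$ is infinite. We view $\ga\in G(k(t))$ as a rational map from $\mathbb{P}^1$ to $G$, and call a point where it is undefined a \emph{pole}. Set
$$\Ga=G(k)^L:=\{\ga(0)\mid \ga\in G(k(t)),\ \ga(\infty)=1,\text{ all poles of $\ga$ lie in }L\setminus k\}.$$
This is a normal subgroup of $G(k)$, which plays the part that $G(k)^+$ plays for isotropic groups. It contains $T(k)$ for every $k$-torus $T$ of $G$ that splits over $L$. If $k$ is a number field and $G$ is almost simple of rank at least $2$, then $\Ga=G(k)$ by \cite{Che90}.

Valuations are non-trivial Krull valuations of any rank, written multiplicatively. A valuation of $k$ is \emph{non-split} if it has only one extension to $L$. For $N\trianglelefteq\Ga$, let $\widehat N$ be the intersection of the closures of $N$ in $\Ga$ for the topologies of all non-split valuations. If there are none, $\widehat N=\Ga$. Our main results are as follows.

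\begin{theorem}\label{main_thm}
Let $N$ be a normal subgroup of $\Ga$ such that $\Ga/N$ has finite exponent. Then $[\widehat N,\widehat N]$ centralizes $[[\Ga,\Ga],\Ga]$ modulo $N$. In particular $\widehat N/N$ is solvable of derived length at most $3$.
\end{theorem}

This is a form of the Margulis--Platonov conjecture for such $N$ that needs no hypothesis on the field. It gives the following congruence subgroup theorem.

\begin{corollary}\label{cong_cor}
Every homomorphism from $\Ga$ onto a finite group with trivial solvable radical is continuous for the topology defined by finitely many valuations of $k$. The same holds for $G(k)$, if $G(k)$ is generated by the subgroups $G(k)^L$ as $L$ runs over the separable quadratic splitting fields of $G$.
\end{corollary}

The last condition holds in type $G_2$, and for hermitian forms over quaternion algebras. Passing to residue fields, we obtain two solvability theorems.

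\begin{theorem}\label{constant_thm}
Let $k_0$ be a finite field or the field of real algebraic numbers, and let $L_0$ be its quadratic extension. Suppose $k\supseteq k_0$ and $L=k\otimes_{k_0}L_0$. Then every finite quotient of $G(k)^L$ is solvable, whatever the type of $G$.
\end{theorem}

\begin{theorem}\label{g2_thm}
Conjecture~\ref{conj} holds for every group of type $G_2$ over every infinite field.
\end{theorem}

In Section~\ref{sec:curves} we factor rational curves in $G$ into pieces that come from quaternion algebras. Theorem~\ref{main_thm} and Corollary~\ref{cong_cor} are proved in Section~\ref{sec:closed}, Theorem~\ref{constant_thm} in Section~\ref{sec:constant}, and Theorem~\ref{g2_thm} in Section~\ref{sec:octonions}. The classification of finite simple groups is not used. We do not prove Conjecture~\ref{conj} in general, and we describe at the end what is missing.

The idea of the proof is to evaluate one curve at two places. At points of $k$ its values are seen by the finite quotient. At points of $L$ its values lie in a split group, where unipotent elements are available. Several ingredients have earlier sources. The quaternionic root subgroups are those of Weisfeiler \cite{Wei71}. Section~\ref{sec:curves} is a version of the factorization of rational loops in compact groups \cite{PS86,Uhl89}, and is close to \cite{RR84}. The denominators in Lemma~\ref{approx_lemma} are modeled on Dress's ring \cite{Dre65}. The plan of first proving continuity and then inducting on the residue field is that of \cite{RSS02}.

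\section{Rational curves with quadratic poles}\label{sec:curves}

The goal of this section is to find generators for $\Ga$. Write $L^1=\{z\in L\mid z\bar z=1\}$.

\begin{lemma}\label{opposite_lemma}
For every Borel subgroup $B$ of $G_L$, the group $T_B:=B\cap\bar B$ is a maximal torus defined over $k$, and conjugation acts by $-1$ on its characters.
\end{lemma}
\begin{proof}
The group $B\cap\bar B$ is defined over $k$. Over $L$ it is the product of a split maximal torus and some root groups. Its unipotent radical is therefore a $k$-subgroup that is split over $L$, hence over $k$. A non-trivial split unipotent $k$-subgroup lies in a proper parabolic $k$-subgroup \cite[Theorem~C.3.8]{CGP15}, so this radical is trivial. Finally $\chi+\bar\chi=0$ for each character $\chi$, since $T_B$ is anisotropic.
\end{proof}

So for each root $\al$ of $T_B$, the subgroup $G_\al$ generated by the root groups $U_{\pm\al}$ is defined over $k$. We call it a \emph{root subgroup}. It is isomorphic to $\SL_1(D)$ for a quaternion division algebra
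$$D=L\oplus jL,\qquad j^2=c\in k^\times,\qquad xj=j\bar x\quad(x\in L).$$
We regard $D$ as a right $L$-space with basis $1,j$. Left multiplication identifies $D\otimes_kL$ with $M_2(L)$, by
$$x+jy\longmapsto\begin{pmatrix}x&c\bar y\\ y&\bar x\end{pmatrix}.$$
Then $G_\al(L)=\SL_2(L)$, and we may assume that $U_\al$ is upper triangular. Note that $D^\times$ is transitive on the $L$-lines of $D$.

For $S\subseteq L\setminus k$, let $\La_S$ be the group of all $\ga\in G(k(t))$ such that $\ga(\infty)=1$ and all poles of $\ga$ lie in $S\cup\bar S$. It is normalized by $G(k)$. We write $\La_S(b)$ for its group of values at a point $b\notin S\cup\bar S$, and for $a\in L\setminus k$ we put $\La_a=\La_{\{a\}}$ and $\Ga_a=\La_a(0)$. A \emph{basic curve} at $a$ is an element
$$(t-a')(t-a'')\I\in\SL_1(D\otimes k(t))\leq G(k(t)),$$
where $\SL_1(D)$ is a root subgroup and $a',a''$ are $D^\times$-conjugates of $a$. It belongs to $\La_a$, and its value at $0$ is $a'a''^{-1}$. We call it \emph{long} if the root is long in its simple factor. In simply laced factors all roots count as long.

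Fix $a$, and put $\pi=t-a$ and $\cO=L[[\pi]]$. Then $L((\pi))$ is the completion of $k(t)$ at the closed point $\{a,\bar a\}$. Let $G^{(r)}$ be the kernel of $G(\cO)\to G(\cO/\pi^r)$, and let $o$ be the base point of $X=G(L((\pi)))/G(\cO)$. The \emph{neighbors} of $o$ are the points of the orbits $G(\cO)\theta^\vee(\pi)o$, for $\theta$ a long root.

\begin{lemma}\label{neighbor_lemma}
The group $G^{(2)}$ fixes each neighbor of $o$. The neighbors of $o$ are exactly the points $eo\neq o$, where $e$ is a long basic curve at $a$.
\end{lemma}
\begin{proof}
Let $T$ be a split maximal torus of $G_L$, let $\theta$ be a long root, and put $p=\theta^\vee(\pi)o$. The group $U_\be(\pi^r\cO)$ fixes $p$ when $r\geq\langle\be,\theta^\vee\rangle$. This pairing is $2$ for $\be=\theta$ and at most $1$ otherwise. By the Iwahori factorization, $G^{(2)}$ fixes $p$ and $G^{(1)}p=U_\theta(\pi\cO)p$. As $G^{(2)}$ is normal in $G(\cO)$, the first claim follows.

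Let $P$ be the parabolic subgroup generated by $T$ and the $U_\be$ with $\langle\be,\theta^\vee\rangle\leq0$. Then $P(L)$ fixes $p$. A point of $G(\cO)p$ lies in $gG^{(1)}p$ for some $g\in G(L)$, and this set depends only on $gP(L)$. Choose a Borel subgroup $B\leq gPg\I$, and change $g$ within $gP(L)$ so that $gTg\I=T_B$. We see that the point lies in $G_\al(\cO)\al^\vee(\pi)o$ for a long root $\al$ of $T_B$.

It remains to work in the tree of $G_\al=\SL_1(D)$ over $L((\pi))$, where this set is the sphere of radius $2$ about $o$. For $a'=dad\I$, the matrix $t-a'\in M_2(\cO)$ has rank one modulo $\pi$, with kernel $dL$ and image $djL$, and its determinant is a uniformizer. As $d$ varies, both $(t-a')o$ and $(t-a')\I o$ therefore run through all vertices adjacent to $o$. So the points $(t-a')(t-a'')\I o$ are the vertices at distance $0$ or $2$.
\end{proof}

\begin{proposition}\label{generation_prop}
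The group $\La_S$ is generated by the long basic curves at the points of $S$.
\end{proposition}
\begin{proof}
The coroots of the long roots span the coroot lattice, and $G$ is simply connected. By the Cartan decomposition, $G(\cO)$ and the elements $\theta^\vee(\pi)$ generate $G(L((\pi)))$. So the neighbor relation extends to a connected invariant graph on $X$. By Lemma~\ref{neighbor_lemma}, the long basic curves at $a$ generate a group that is transitive on $X$.

Given $\ga\in\La_S$ with a pole at $a$, we can thus remove the poles $a,\bar a$ by multiplying on the left by such curves. This creates no new poles. After finitely many steps we reach a morphism $\mathbb{P}^1\to G$, which is constant and hence equal to $1$.
\end{proof}

In particular $\La_S(0)$ is generated by the normal subgroups $\Ga_a$ with $a\in S$, and $\Ga_a$ is generated by the elements $a'a''^{-1}$. It follows that
\begin{equation}\label{scaling}
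\Ga_{\bar a}=\Ga_a=\Ga_{sa}\qquad\text{for all } s\in k^\times.
\end{equation}
Any $k$-homomorphism $\lambda$ from the norm one torus of $L$ to $G$ gives curves $\lambda\bigl((t-a)/(t-\bar a)\bigr)\in\La_a$. By Hilbert's Theorem 90, $\lambda(L^1)\leq\Ga$. A $k$-torus of $G$ that splits over $L$ is a product of such tori, so its $k$-points lie in $\Ga$.

\section{Finite exponent implies almost closed}\label{sec:closed}

We now turn to Theorem~\ref{main_thm}. The first lemma connects the values of curves in $G(L)$ with the quotients of $\Ga$.

\begin{lemma}\label{commute_lemma}
Let $N\trianglelefteq\Ga$, and let $S\subseteq L\setminus k$ be such that $\Ga_a\leq N$ for all $a\in S$. Let $b\in L\setminus k$ lie outside $S\cup\bar S$. If $g,g'\in\Ga\cap\La_S(b)$, then $[g,g']$ centralizes $\Ga_b$ modulo $N$.
\end{lemma}
\begin{proof}
Choose $\ga\in g\La_S$ and $\ga'\in g'\La_S$ with $\ga(b)=\ga'(b)=1$. Put $h=[g,g']$ and $\eta=[\ga,\ga']\in h\La_S$. At the point $b$ we have $\ga,\ga'\in G^{(1)}$, so $\eta\in G^{(2)}$.

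Let $e$ be a long basic curve at $b$. By Lemma~\ref{neighbor_lemma}, $\eta$ fixes $eo$, so $e\I\eta e$ has no pole at $b$ or $\bar b$. Its value at $\infty$ is $h$. Hence $e\I\eta e\in h\La_S$. Since $\La_S(0)\leq N$, both $\eta(0)$ and $e(0)\I\eta(0)e(0)$ lie in $hN$. Thus $h$ commutes with $e(0)$ modulo $N$, and the elements $e(0)$ generate $\Ga_b$.
\end{proof}

To use this we must show that $\La_S(b)$ is large. Let $R_0$ be the subring of $L$ generated by $L^1$. For $a\in L\setminus k$ and $y\in k$, put $\de=a-\bar a$. Then
\begin{equation}\label{cayley}
\frac{\de y}{1+ya}=1-\frac{1+y\bar a}{1+ya}\in R_0 .
\end{equation}
For $y\neq0$ the inverse of this element is $(y\I+a)/\de$, so the fraction field of $R_0$ is $L$. A valuation ring of $L$ contains $R_0$ exactly when $|\bar x|=|x|$ for all $x$, that is, when it lies over a non-split valuation.

For the rest of the section fix $B$, the root system $\Phi$ of $T_B$, and Chevalley parametrizations $x_\al\colon L\to U_\al(L)$.

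\begin{lemma}\label{root_lemma}
There are constants $c_\al\in L^\times$, for $\al\in\Phi$, with the following property. Let $S\subseteq L\setminus k$, and let $b\in L\setminus k$ lie outside $S\cup\bar S$. For $a\in S$ put $u_a=(b-a)/(b-\bar a)$, and let $R$ be the ring generated by $R_0$ and all $u_a^{\pm1}$. Then for all $a\in S$ and $\al\in\Phi$,
$$x_\al\bigl(c_\al(u_a-1)(u_a\bar u_a-1)R\bigr)\leq\La_S(b),$$
and $(u_a-1)(u_a\bar u_a-1)\neq0$.
\end{lemma}
\begin{proof}
We work in $G_\al=\SL_1(D)$. Let $E\leq\SL_2(L)$ be the group of values at $b$ of the curves in $\La_S\cap G_\al(k(t))$. Let $J$ be the additive group of those $Y\in L$ for which $x(Y):=\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$ lies in $E$. The group of curves is normalized by $D^\times$, and by $t-a$ for each $a\in S$. So $E$ is normalized by $\diag(\ell,\bar\ell)$ for $\ell\in L^\times$, and by $\diag(b-a,b-\bar a)$. Hence $J$ is an $R$-module.

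Fix $a\in S$, and write $u=u_a$, $\nu=u\bar u$ and $h=\diag(u,1)$. Consider the elements $w=1+j$ and $w'=u+j$ of $D^\times$. The commutator of $t-a$ with $w'^{-1}(t-a)w$ has reduced norm $1$ and lies in $\La_a$. Its value at $b$ is $hph\I p\I$, where
$$p=w'^{-1}hw=\frac1{\nu-c}\begin{pmatrix}\bar u&-c\\-1&u\end{pmatrix}\begin{pmatrix}u&uc\\1&1\end{pmatrix}
=x(Y)\diag\Bigl(1,\frac{u(1-c)}{\nu-c}\Bigr),\qquad Y=\frac{c(\nu-1)}{u(1-c)}.$$
Here $1-c$ and $\nu-c$ are non-zero, being reduced norms of non-zero elements. We get $hph\I p\I=x((u-1)Y)$. So $J$ contains $(u-1)(\nu-1)c/(1-c)$, which gives the first claim. Finally $u\neq1$ because $a\neq\bar a$. Also $\nu\neq1$, because the norms of $b-a$ and $b-\bar a$ differ by $(a-\bar a)(b-\bar b)$.
\end{proof}

The next lemma says that a point $b$ can be moved slightly, in a given valuation, so that $\La_a(b)$ contains two prescribed elements close to $1$.

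\begin{lemma}\label{approx_lemma}
Fix a non-split valuation and $a\in L\setminus k$. Let $s_1\in k$ be such that $\bar a+s_1\notin\{a,\bar a\}$, and let $W$ be a neighborhood of $s_1$ in $k$. Then there is a neighborhood $\mathcal U$ of $1$ in $G(L)$ such that for all $g,g'\in\mathcal U$ there exists $s\in W$ with $\bar a+s\notin\{a,\bar a\}$ and $g,g'\in\La_a(\bar a+s)$.
\end{lemma}
\begin{proof}
Shrink $W$ so that $\bar a+s\notin\{a,\bar a\}$ for all $s\in W$. Put $\de=a-\bar a$. For $b=\bar a+s$ we have $u_a=1-\de/s$ and $u_a\bar u_a-1=-\de^2/s^2$. By Lemma~\ref{root_lemma},
\begin{equation}\label{level}
x_\al(c_\al\de^3s^{-3}R_0)\leq\La_a(\bar a+s)\qquad\text{for all }\al\in\Phi.
\end{equation}

Let $n=2(|\Phi|+4\dim T_B)$. We claim that for all $X_1,\dots,X_n\in L$ close enough to $0$, there is $s\in W$ with $X_i\in c_\al\de^3s^{-3}R_0$ for all $i$ and $\al$.

For $y\in k$ put $f(y)=(1+ya)(1+y\bar a)\in k^\times$. By \eqref{cayley} and the identity $1/(1+ya)=1-ay/(1+ya)$, there is a non-zero $r\in R_0$ such that $r/f(y)$ and $ry/f(y)$ lie in $R_0$ for all $y\in k$. Choose $\varepsilon\in L^\times$ such that $\varepsilon$ and $\varepsilon a$ lie in $r^{6n}c_\al\de^3s_1^{-3}R_0$ for all $\al$. Write $X_i=\varepsilon(y_{2i-1}+y_{2i}a)$ with $y_1,\dots,y_{2n}\in k$, and put
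$$f=\prod_{m=1}^{2n}f(y_m),\qquad s=s_1/f.$$
Then $r^{6n}y_m\in f^3R_0$ for every $m$. Hence $X_i\in c_\al\de^3s_1^{-3}f^3R_0=c_\al\de^3s^{-3}R_0$. As the $X_i$ tend to $0$, so do the $y_m$, and $s$ tends to $s_1$. This proves the claim.

An element of $G(L)$ close to $1$ lies in the big cell. It is a product of $|\Phi|$ root elements with parameters close to $0$, and of $\dim T_B$ elements $\al^\vee(1+z)$ with $z$ close to $0$. We can write $z=XY$ with $X$ and $Y$ both close to $0$, and
$$\al^\vee(1+z)=x_{-\al}\Bigl(\frac{-Y}{1+z}\Bigr)x_\al(X)x_{-\al}(Y)x_\al\Bigl(\frac{-X}{1+z}\Bigr).$$
So two such elements involve $n$ root elements in all, with parameters close to $0$. The claim and \eqref{level} finish the proof.
\end{proof}

With these three lemmas in hand we can prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main_thm}]
We first find $a$ with $\Ga_a\leq N$. Let $m$ be the exponent of $\Ga/N$. Since $L^1$ is infinite, there is $\zeta=\ell/\bar\ell$ with $\zeta^{2m}\neq1$. Then $a:=\ell^{2m}=(\ell\bar\ell)^m\zeta^m$ is not in $k$. The generators of $\Ga_a$ have the form $(d\zeta d\I)^m(d'\zeta d'^{-1})^{-m}$ with $d,d'\in D^\times$. The conjugates of $\zeta$ lie in $\Ga$, so indeed $\Ga_a\leq N$.

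Now let $g,g'\in\widehat N$ and $h=[g,g']$. Let $M\trianglelefteq\Ga$ be the centralizer modulo $N$ of the normal closure of $h$ in $\Ga$. We must show that $[[\Ga,\Ga],\Ga]\leq M$. Set
$$S=\{b\in L\setminus k\mid\Ga_b\leq M\}.$$
This set is stable under conjugation and contains $a$. By \eqref{scaling}, it suffices to show that $[\Ga,\Ga]$ centralizes $\Ga_b$ modulo $M$ whenever $b=\bar a+s_1$ with $s_1\in k$. This is clear for $b\in S$, so assume $b\notin S$.

We claim that $b$ lies in the closure of $S$ for every non-split valuation. Let $W$ be a neighborhood of $s_1$, and take $\mathcal U$ from Lemma~\ref{approx_lemma}. As $g$ and $g'$ lie in the closure of $N$, we can choose $g_1\in gN\cap\mathcal U$ and $g_1'\in g'N\cap\mathcal U$. Then $g_1,g_1'\in\La_a(\bar a+s)$ for some $s\in W$. By Lemma~\ref{commute_lemma}, $h$ centralizes $\Ga_{\bar a+s}$ modulo $N$. Since $\Ga_{\bar a+s}$ is normal in $\Ga$, it lies in $M$. So $\bar a+s\in S$, as claimed.

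Let $R$ be the ring attached to $S$ and $b$ in Lemma~\ref{root_lemma}. Its fraction field is $L$. If $R\neq L$, then $R$ lies in a proper valuation ring of $L$. This ring contains $R_0$, so the valuation is non-split. All the elements $(b-a')/(b-\bar a')$ with $a'\in S$ are units for it. But they tend to $0$ as $a'$ tends to $b$, which contradicts the claim.

Hence $R=L$. By Lemma~\ref{root_lemma}, $\La_S(b)$ contains all the root groups $U_\al(L)$, so $\La_S(b)=G(L)$. Lemma~\ref{commute_lemma}, applied to $M$ and $S$, now shows that $[\Ga,\Ga]$ centralizes $\Ga_b$ modulo $M$. This proves the first assertion. The second derived subgroup of $\widehat N$ lies in both $[\widehat N,\widehat N]$ and $[[\Ga,\Ga],\Ga]$, so it is abelian modulo $N$.
\end{proof}

Call a finite group \emph{monolithic} if it has a unique minimal normal subgroup, its \emph{socle}, and this subgroup is non-abelian. Every non-trivial normal subgroup of a monolithic group is non-solvable and has trivial centralizer. Every non-solvable finite group has a monolithic quotient. A finite group with trivial solvable radical embeds in the product of its monolithic quotients. So Corollary~\ref{cong_cor} is a consequence of the following.

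\begin{corollary}\label{mono_cor}
Let $\Ga\leq\D\leq G(k)$, and let $\varphi$ be a homomorphism from $\D$ onto a monolithic group with $\varphi(\Ga)\neq1$. Then $\varphi$ is continuous for some non-split valuation.
\end{corollary}
\begin{proof}
Put $N=\Ga\cap\ker\varphi$. The closure of $N$ in $\Ga$ for any valuation is normal in $\D$. So it either equals $N$, or contains the preimage of the socle in $\Ga$. As $\widehat N/N$ is solvable, $N$ is closed for some non-split valuation, and hence open in $\Ga$. Choose finitely many $h_i\in\Ga$ whose images generate $\varphi(\Ga)$. If $g\in\D$ is close to $1$, then all $[g,h_i]$ lie in $N$. So $\varphi(g)$ centralizes $\varphi(\Ga)$ and is trivial.
\end{proof}

\section{Constant quadratic extensions and groups of any type}\label{sec:constant}

Here we prove Theorem~\ref{constant_thm}. The \emph{Kronecker dimension} of a field is its transcendence degree over the prime field, plus $1$ in characteristic $0$. If it is finite, then every valuation has finite rank, and the residue field has smaller Kronecker dimension. We write $k_v$ for a completion, and use a tilde for residue fields and residue algebras.

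\begin{proposition}\label{aniso_prop}
In Corollary~\ref{mono_cor}, assume that $G$ is absolutely almost simple and that $k$ has finite Kronecker dimension. Then $\varphi$ is continuous for a non-split valuation $v$ of rank one such that $G$ is anisotropic over $k_v$.
\end{proposition}
\begin{proof}
The valuation from Corollary~\ref{mono_cor} has a coarsening $v$ of rank one. It is non-split and defines the same topology. Suppose that $G$ is isotropic over $k_v$, and let $G^+=G(k_v)^+$. We use two theorems. By \cite{Tit64}, a subgroup of $G(k_v)$ normalized by $G^+$ is central or contains $G^+$. By \cite[Th\'eor\`eme~7.2]{Gil09}, $G^+$ is the group of elements that are $R$-equivalent to $1$. The latter gives $\Ga\leq G^+$.

The Borel subgroups over $L_v$ that are opposite to their conjugates form an open $G(k_v)$-stable set. Those defined over $L$ are dense in it, and $L^1$ is dense in $L_v^1$. So the closure of $\Ga$ in $G(k_v)$ contains $T_B(k_v)$ for every $B$ in this set. These tori generate a non-central normal subgroup of $G(k_v)$, so the closure of $\Ga$ contains $G^+$.

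The closure of $N=\Ga\cap\ker\varphi$ has finite index in that of $\Ga$. It therefore contains $G^+$, which has no proper subgroup of finite index. Since $N$ is closed in $\Ga$, we get $N=\Ga$, a contradiction.
\end{proof}

\begin{lemma}\label{residue_lemma}
Let $v$ be a valuation of rank one such that $G$ is anisotropic over $k_v$ and $\tilde L/\tilde k$ is a separable quadratic extension. Suppose that $\varphi$ is a $v$-continuous homomorphism from $\Ga$ onto a monolithic group. Then there is a simply connected semisimple $\tilde k$-group $H$, anisotropic over $\tilde k$ and split over $\tilde L$, such that $H(\tilde k)^{\tilde L}$ has a non-solvable finite quotient.
\end{lemma}
\begin{proof}
We use the Bruhat--Tits building of the split group $G_L$; see \cite[Sections~6.4 and 7.4]{BT72} and \cite[Section~4.6]{BT84}. Conjugation acts on it. On the apartment of $T_B$ it acts as a point reflection, with fixed point $x_B$ say.

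We claim that $x_B$ does not depend on $B$. It is enough to compare two Borel subgroups $B,B'$ that are adjacent in the spherical building. Their tori lie in one Levi $k$-subgroup $T_BG_\al$, with $G_\al=\SL_1(D)$. The building of this subgroup is the product of a Euclidean space, on which conjugation has a single fixed point, and the tree of norms on the $L$-space $D$. As $D$ remains a division algebra over $k_v$, the function $\|w\|=|\Nrd w|^{1/2}$ is a norm. Choose a unit $\omega\in L$ with $\omega-\bar\omega$ a unit. For $w=x+jy$ we have $\omega w-w\bar\omega=x(\omega-\bar\omega)$. Hence $\|w\|=\max(\|x\|,\|jy\|)$. So the norm is split by every basis $d,dj$, and its class lies on the lines of both $T_B$ and $T_{B'}$. This class is fixed by conjugation. Thus $x_B=x_{B'}$.

Call this point $x$, and let $P\leq G(L)$ be its parahoric subgroup. Every root subgroup $\SL_1(D)$ preserves the norm on $D$, so it lies in $P$. Hence $\Ga\leq P$. The group $P$ has normal congruence subgroups $P_r$, for real $r>0$. They form a basis of neighborhoods of $1$ and satisfy $[P_r,P_{r'}]\leq P_{r+r'}$. Their union is the kernel of a surjection $\rho\colon P\to\sH(\tilde L)$, where $\sH$ is a split reductive group. By continuity, $\varphi(\Ga\cap P_r)$ is a nilpotent normal subgroup, so it is trivial. Thus $\varphi$ factors through $\rho(\Ga)$.

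Conjugation induces a $\tilde k$-structure on $\sH$. Each $B$ reduces to a Borel subgroup of $\sH$, and $T_B$ reduces to a maximal torus of it, on whose characters conjugation acts by $-1$. As $\rho$ is onto, every Borel subgroup of $\sH$ over $\tilde L$ arises in this way, and so it is opposite to its conjugate. Hence $\sH$ has no proper parabolic $\tilde k$-subgroup. Let $H$ be the simply connected cover of its derived group. Let $\Ga'$ be the image of $H(\tilde k)^{\tilde L}$ in $\sH(\tilde k)$, which is a normal subgroup.

Consider a root subgroup $G_\al=\SL_1(D)$ for the torus $T_B$. If $\|j\|\notin|k^\times|$, then $\al$ is not a root of $\sH$, and $\SL_1(D)$ reduces into the reduction of $T_B$. If $\|j\|\in|k^\times|$, then $\tilde D$ is a quaternion algebra, and $\SL_1(D)$ reduces into the root subgroup $\SL_1(\tilde D)$. All root subgroups of $\sH$ arise in this way. In this second case every element of $D^\times$ is a unit up to a factor in $k^\times$. So the generators $a'a''^{-1}$ for $D$ reduce into $\Ga'$, and those for $\tilde D$ lift to $\Ga$.

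By Proposition~\ref{generation_prop}, $\Ga'\leq\rho(\Ga)$, and $\rho(\Ga)/\Ga'$ is generated by elements of the tori attached to the Borel subgroups of $\sH$. For adjacent Borel subgroups, these tori are conjugate under some $d\in\tilde D^\times$. Corresponding elements differ by a commutator $d\ell d\I\ell\I$ with $\ell\in\tilde L^\times$, and this lies in $\Ga'$. So the groups of $\tilde k$-points of all these tori have the same image modulo $\Ga'$. Thus $\rho(\Ga)/\Ga'$ is abelian, and the image of $\Ga'$ contains the socle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constant_thm}]
Suppose that $\Ga$ has a monolithic quotient. Replacing $k$ by a sufficiently large finitely generated extension of $k_0$, we may assume that its Kronecker dimension is finite. Take a counterexample for which this dimension is minimal. The $k$-simple factors of $G$ are absolutely almost simple, since the Weil restriction of a split group is isotropic. The group $\Ga$ is the product of the corresponding groups for the factors, and a monolithic quotient factors through one of them. So we may assume that $G$ is absolutely almost simple.

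Let $v$ be as in Proposition~\ref{aniso_prop}. We check that $v$ is trivial on $k_0$. This is clear if $k_0$ is finite. Otherwise, for each prime $p$ the roots $z,\bar z$ of $pX^2-X+p$ lie in $L^1$. They are units, so $1/p=z+\bar z$ is integral. Thus $v$ is trivial on $\mathbb{Q}$, and hence on $k_0$.

It follows that $\tilde k\supseteq k_0$, and that $\tilde L=\tilde k\otimes_{k_0}L_0$ is a separable quadratic extension of $\tilde k$. Lemma~\ref{residue_lemma} gives a counterexample over $\tilde k$, which contradicts minimality.
\end{proof}

\section{Octonion algebras, and some conclusions}\label{sec:octonions}

In type $G_2$ we can control all of $G(k)$, and we can also handle ramified valuations. Let $C$ be a quaternion or octonion division algebra over $k$, with norm form $q$. Put $G_C=\SL_1(C)$ in the first case and $G_C=\Aut(C)$ in the second. Then $G_C$ is anisotropic, and it is split by every separable quadratic subfield of $C$. It acts faithfully on $C$ by isometries, through left multiplication in the first case.

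We recall some facts on octonions \cite{Jac58,SV00}. For a quaternion subalgebra $D$ we have $C=D\oplus D\ell$, where $\ell$ is any non-zero element of $D^\perp$. For $d\in D^\times$ and $b\in\SL_1(D)$, the map
\begin{equation}\label{automorphism}
x+y\ell\longmapsto dxd\I+(b\,dyd\I)\ell
\end{equation}
is an automorphism. Those with $d=1$ form the pointwise stabilizer $G^D\cong\SL_1(D)$ of $D$. The pointwise stabilizer of a separable quadratic subfield $L$ is $\SU(L^\perp)$, for an anisotropic hermitian form of rank $3$.

\begin{lemma}\label{g2_generation}
If $C$ is an octonion algebra, then the subgroups $G^D$ generate $G_C(k)$. In both cases the subgroups $G_C(k)^L$ generate $G_C(k)$.
\end{lemma}
\begin{proof}
Let $C$ be an octonion algebra. The elements of $G_C$ whose fixed algebra is \'etale of dimension $2$ include a dense open set. As $G_C(k)$ is Zariski-dense \cite[Corollary~18.3]{Bor91}, each of its elements is a product of two such elements. So it suffices to treat $g\in\SU(L^\perp)$. For $0\neq y\in L^\perp$, the stabilizer of $y$ in this group is $G^D$ with $D=L\oplus Ly$. It is the special unitary group of the plane orthogonal to $y$, and it is transitive on the vectors of any given length in that plane. Given $x\neq0$ in $L^\perp$, choose $y$ orthogonal to $x$ and $gx$. Then $g$ is the product of an element fixing $y$ and an element fixing $x$.

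Every element of a group $\SL_1(D)$ lies in $L^1$ for some separable quadratic subfield $L$ of $D$. By the last paragraph of Section~\ref{sec:curves}, it lies in $G_C(k)^L$.
\end{proof}

Quasi-reflections generate the isometry group of an anisotropic hermitian form over a quaternion division algebra $D$, and each lies in a copy of $\SL_1(D)$. So these groups also satisfy the last condition of Corollary~\ref{cong_cor}.

\begin{proof}[Proof of Theorem~\ref{g2_thm}]
A group of type $G_2$ is either split, in which case $G(k)$ is an infinite simple group, or it is $\Aut(C)$ for an octonion division algebra $C$. We show, for quaternion and octonion division algebras together, that $G_C(k)$ has no monolithic quotient.

Suppose that $\varphi$ maps $G_C(k)$ onto a monolithic group. As before, we may assume that the Kronecker dimension of $k$ is finite, and minimal among counterexamples. By Lemma~\ref{g2_generation} and Proposition~\ref{aniso_prop}, $\varphi$ is continuous for a valuation $v$ of rank one such that $C$ remains a division algebra over $k_v$. So $\|x\|=|q(x)|^{1/2}$ is a multiplicative ultrametric norm, which defines the topology of $C$. The polar form of $q$ satisfies $|\langle x,y\rangle|\leq\|x\|\,\|y\|$.

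In the orthogonal group $O(q)$ consider the normal subgroups
$$O_r=\{g\mid\|gx-x\|\leq r\|x\|\text{ for all }x\},\qquad O_+=\{g\mid\|gx-x\|<\|x\|\text{ for all }x\neq0\},$$
where $0<r<1$. The $O_r$ form a basis of neighborhoods of $1$, and $[O_r,O_{r'}]\leq O_{rr'}$. So $\varphi(G_C(k)\cap O_r)$ is nilpotent and normal, hence trivial. Let $s_x$ be the reflection in $x$. If $g\in O_+$, then $[g,s_x]=s_{gx}s_x$ lies in $O_r$ as soon as $r\geq\|gx-x\|/\|x\|$. Reflections generate $O(q)$, so $O_+$ is abelian modulo $\bigcup_rO_r$. Hence $\varphi$ is also trivial on $G_C(k)\cap O_+$.

Thus $\varphi$ factors through the action of $G_C(k)$ on
$$\operatorname{gr}C=\bigoplus_r\ \{x\mid\|x\|\leq r\}\,/\,\{x\mid\|x\|<r\},$$
where $r$ runs over representatives of the values of the norm modulo $|k^\times|$, including $r=1$. This $\tilde k$-space has dimension at most $\dim C$. The summand for $r=1$ is the residue algebra $\tilde C$, which has an anisotropic multiplicative form $\tilde q$. Multiplication by an element of norm $r$ identifies every other summand with $\tilde C$. So the action is through a finite product of copies of $O(\tilde q)$. By \cite{Kap53}, $\tilde C$ is a composition algebra, or a purely inseparable field in characteristic $2$ on which the polar form of $\tilde q$ vanishes. There are three cases.

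Suppose first that $\tilde C$ is commutative. Then $\dim\tilde C\leq2$ or the polar form vanishes. In either case $O(\tilde q)$ is solvable, a contradiction.

Next suppose that $\tilde C$ is not commutative and $\dim\tilde C=\dim C$, so $\operatorname{gr}C=\tilde C$. We claim that $G_C(k)\to G_{\tilde C}(\tilde k)$ is onto. For quaternions this holds because each element of norm one other than $-1$ has the form $y\bar y\I$, and $y$ can be lifted. For octonions, lift two generators of a quaternion subalgebra $\tilde D$ of $\tilde C$. They generate a quaternion subalgebra $D$ of $C$ with residue algebra $\tilde D$. Since $\tilde D$ is non-degenerate, we can choose $\ell\in D^\perp$ with $\|\ell\|=1$ and residue in $\tilde D^\perp$. By \eqref{automorphism} and the quaternion case, $G^D$ maps onto $G^{\tilde D}$. The claim follows from Lemma~\ref{g2_generation}. So $G_{\tilde C}(\tilde k)$ has a monolithic quotient, contrary to minimality.

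Finally suppose that $C$ is an octonion algebra and $\tilde C$ is a quaternion algebra. As above, $\tilde C=\tilde D$ for a quaternion subalgebra $D$, and $\operatorname{gr}C=\tilde D\oplus\tilde D\tilde\ell$. By \eqref{automorphism}, $G_C(k)$ induces all of $\Aut(\tilde D)=\tilde D^\times/\tilde k^\times$ on the first summand. An element that acts trivially on $\tilde D$ is determined on $\operatorname{gr}C$ by the image $b\tilde\ell$ of $\tilde\ell$. Here $b\in\SL_1(\tilde D)$, and every such $b$ occurs. So the image of $G_C(k)$ is an extension of $\tilde D^\times/\tilde k^\times$ by $\SL_1(\tilde D)$. By minimality all finite quotients of $\SL_1(\tilde D)$ are solvable, and $\tilde D^\times/\SL_1(\tilde D)$ is abelian. Hence all finite quotients of the image are solvable. This contradiction completes the proof.
\end{proof}

We can now return to $BN$-pairs. A $BN$-pair is \emph{virtually trivial} if its building is finite. No splitting is assumed in the following.

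\begin{corollary}\label{bn_cor}
Let $G$ be a group of type $G_2$ over an infinite field $k$. Then every irreducible component of a virtually trivial $BN$-pair of $G(k)$ has rank $1$.
\end{corollary}
\begin{proof}
Otherwise a finite quotient of $G(k)$ acts faithfully and strongly transitively on a thick irreducible building of rank at least $2$. This quotient is solvable, so it has a non-trivial abelian normal subgroup $A$. Every non-trivial normal subgroup is transitive on chambers \cite[Lemma~6.61]{AB08}. So the stabilizer in $A$ of a vertex is non-trivial, and it is the subgroup of $A$ that fixes all vertices of that type. It is therefore normal, but it is not transitive on chambers, which is absurd.
\end{proof}

In conclusion, Conjecture~\ref{conj} is settled in type $G_2$. For the other groups that split over a quadratic extension, two questions remain. The first concerns the finite quotients of $G(k)/G(k)^L$, about which we say nothing in general. The second concerns the valuations that ramify in $L$. Corollary~\ref{cong_cor} does cover them, but the residual group need not split over a quadratic extension, so our induction stops there. For example, a special unitary group can reduce to the orthogonal group of an arbitrary anisotropic form. Groups that stay anisotropic over every quadratic extension are outside the method, since they contain no one-dimensional tori.

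\end{document}
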